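\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Vanishing of the $2$-adic $\mu$-invariant over real quadratic fields}
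\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The denominators of the zeta values of a real quadratic field are now understood. Their numerators lead to class groups in cyclotomic towers, where the basic open problem is Iwasawa's conjecture that $\mu=0$. Ferrero and Washington proved this for abelian extensions of $\Q$. We prove it at the prime $2$ for every totally real abelian extension of a real quadratic field, and for every totally real field of degree at most $4$. The proof uses modular symbols with denominators a power of $2$, Kato's Euler system, and one auxiliary prime.
\end{abstract}

\section{Introduction}

Let $\mathcal A$ be a narrow ideal class of a real quadratic field $F$. Duke \cite{Du} wrote the value $\zeta(1-n,\mathcal A)$ as $\Psi_n(A)/\mathrm{j}_n$, where $\Psi_n(A)$ is a higher Rademacher symbol and $\mathrm{j}_n$ is the denominator of $\zeta(1-2n)$. O'Sullivan \cite{OS} proved Duke's conjecture that $\Psi_n(A)$ is an integer, using Kummer congruences. Bekki and Sakamoto \cite{BS} gave another proof and showed that $\mathrm{j}_n$ is the best possible denominator.

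This leaves the numerators. The Kummer congruences over $F$ produce $p$-adic $L$-functions \cite{DR}, and Iwasawa theory ties their divisibility by $p$ to the class groups of abelian extensions of $F$ in cyclotomic towers. For a number field $L$ and a prime $p$, the exponent of $p$ in the class number of the $j$th layer of the cyclotomic $\Z_p$-extension of $L$ is
\[
\mu_p(L)\,p^j+\lambda_p(L)\,j+O(1).
\]

\begin{conj}[Iwasawa]\label{con}
We have $\mu_p(L)=0$ for every number field $L$ and every prime $p$.
\end{conj}

Ferrero and Washington \cite{FW} proved this when $L/\Q$ is abelian, and Sinnott \cite{Si} found a second proof. Iwasawa \cite{Iw} showed that the vanishing passes to Galois $p$-extensions, provided the base is totally imaginary when $p=2$. Beyond this there are criteria that apply when certain class groups or cohomology groups vanish; see \cite{DRS} and its references. A proof for CM fields is claimed in the preprint \cite{Mi}, but the recent literature treats the conjecture as open. For instance, Burungale and Tian \cite{BT} work around the unknown vanishing of $\mu_2$ for the $S_3$-fields cut out by the $2$-torsion of elliptic curves.

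Let $P_L$ be the permutation representation of $G_\Q=\Gal(\overline\Q/\Q)$ on the embeddings of $L$, with coefficients in $\overline{\F}_2$. Our main result is the following.

\begin{theorem}\label{main}
Let $L$ be a totally real number field such that every composition factor of $P_L$ has dimension at most $2$. Then $\mu_2(L)=0$.
\end{theorem}

\begin{cor}\label{cor}
Conjecture \ref{con} is true for $p=2$ and every totally real field $L$ of the following kinds:
\begin{enumerate}
\item an abelian extension of a real quadratic field;
\item a field of degree at most $4$;
\item a sextic field with Galois closure of group $A_5$;
\item a field obtained from one of these by repeatedly taking Galois $2$-extensions and composita with abelian fields.
\end{enumerate}
\end{cor}

No condition is placed on class numbers, on ramification, or on the splitting of $2$. The results are limited to $p=2$ and to class groups in the ordinary sense. We do not prove the analogue for narrow class groups, which is what governs the exact power of $2$ in the zeta values. Section \ref{further} reduces that question, for our fields, to one about signs of units.

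The Artin representations attached to $L$ are even, so they do not come from holomorphic modular forms. Modulo $2$ they do. Section \ref{red} expresses $\mu_2(L)$ in terms of the cohomology of the composition factors $\rho$ of $P_L$, and Section \ref{div} studies a weight $2$ newform lifting $\rho$. Its modular symbols with $2$-power denominators satisfy no nontrivial relation modulo $2$ over the Iwasawa algebra. From this we find that one local coordinate of Kato's zeta element has the least possible divisibility among all its tame twists. The auxiliary prime chosen in Section \ref{aux} turns this into a bound for a Selmer group in Section \ref{pf}. Complex conjugation acts trivially on $\rho$, so the real place has to be included in the argument. The condition we impose there is a line that comes from the lift to characteristic $0$.

Several ideas here have earlier sources. Kim and Sun \cite{KS} studied the generation of homology by modular symbols with $p$-power denominators, with a view to analytic $\mu$-invariants. Our use of arithmetic subgroups of $\SL_2(\Z[1/2])$ is in the spirit of Ihara's lemma. The method of Euler systems is due to Kolyvagin; see \cite{MR}, and \cite{BT} for Kato's system at the prime $2$. We do not use derivative classes. Instead we control a R\'edei-type symbol by a Frobenius element in a Heisenberg extension, as in work on governing fields such as \cite{Sm}.

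\section{Preliminaries}

\subsection{The number $h(V)$}

Let $\cO$ be the ring of integers of a finite extension of $\Q_2$, with uniformizer $\varpi$ and residue field $\F$. We enlarge $\cO$ whenever necessary, and we fix an isomorphism $\C\cong\overline\Q_2$. Let $\Q_\infty=\bigcup\Q_j$ be the $\Z_2$-extension of $\Q$, with group $\mathcal G=\Z_2^\times/\{\pm1\}$. Set
\[
\Lambda:=\cO[[\mathcal G]]=\cO[[X]],\qquad A:=\Lambda_{(\varpi)},\qquad k:=A/\varpi A=\F((X)).
\]
The ring $A$ is a discrete valuation ring. Let $\kappa:G_\Q\to\Lambda^\times$ be the inverse of the natural character. The image in $k$ of a nontrivial element of $\mathcal G$ is transcendental over $\F$.

Let $\Sigma$ be a finite set of places containing $2$ and $\infty$, and let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$. All cohomology is continuous. For finitely generated $\Lambda$-modules the local and global cohomology groups are finitely generated. If $\varpi$ kills the module, then tensoring them with $A$ gives the cohomology of the associated $k$-vector space. The duality theorems and Euler characteristic formulas of \cite[Chs.~7, 8]{NSW} hold for such spaces: apply them modulo $X^n$, take the inverse limit, and invert $X$. Signs and Tate twists may be ignored over $k$.

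Let $V$ be a finite dimensional $\F$-representation of $G_\Sigma$. Call $V$ \emph{real} if complex conjugation $\sigma_\infty$ acts trivially. Put
\[
W:=V\otimes_\F k(\kappa),\qquad W^*:=\operatorname{Hom}_k(W,k),\qquad h(V):=\dim_k H^1(G_\Sigma,W).
\]
The decomposition group of any prime $q$ contains an element that is trivial on $V$ and has $\kappa\ne1$. So $W$ and $W^*$ have no local invariants at $q$. Duality and the local Euler characteristic formula then give $H^2(\Q_q,W)=0$ and
\begin{equation}\label{loc}
H^1(\Q_q,W)=0\quad(q\text{ odd}),\qquad \dim H^1(\Q_2,W)=\dim V.
\end{equation}
The same holds for $W^*$. In particular $H^1(G_\Sigma,W)$ does not change when $\Sigma$ is enlarged.

Suppose $V$ is real, so that $H^1(\R,W)=W$. Choose subspaces $\mathcal F_2\subseteq H^1(\Q_2,W)$ and $\mathcal F_\infty\subseteq W$. Let $\mathrm{Sel}\subseteq H^1(G_\Sigma,W)$ be the subspace they define, and let $\mathrm{Sel}^*\subseteq H^1(G_\Sigma,W^*)$ be defined by their annihilators. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} reads
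\begin{equation}\label{gw}
\dim\mathrm{Sel}-\dim\mathrm{Sel}^*=\dim\mathcal F_2+\dim\mathcal F_\infty-\dim V.
\end{equation}
Imposing no conditions shows that
\begin{equation}\label{low}
h(V)\ge\dim V\qquad\text{for real $V$.}
\end{equation}

\subsection{The newform $f$}

Let $\rho:G_\Q\to\GL_2(\F)$ be continuous and absolutely irreducible.

\begin{lemma}\label{tau}
There is $\tau\in G_\Q$, trivial on all abelian extensions and on all Galois $2$-extensions of $\Q$, such that $\rho(\tau)$ has nonzero trace and does not have the eigenvalue $1$.
\end{lemma}
\begin{proof}
A normal $2$-subgroup of the image of $\rho$ acts trivially, by irreducibility. The image is not abelian, so its commutator subgroup contains an element of odd order greater than $1$. Lift this to the closed commutator subgroup of $G_\Q$, and let $\tau$ be the prime-to-$2$ component of the lift. The eigenvalues of $\rho(\tau)$ are $\zeta$ and $\zeta^{-1}$ with $\zeta\neq1$. Their sum is nonzero because $\zeta^2\ne1$.
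\end{proof}

\begin{lemma}\label{mod}
There is a newform $f=\sum a_ne^{2\pi inz}$ of weight $2$, character $\varepsilon$ and level $N$, with $4\nmid N$, whose $2$-adic representation reduces to $\rho$.
\end{lemma}
\begin{proof}
Every representation is odd in characteristic $2$. By Serre's conjecture \cite{KW,Ki}, $\rho$ arises from an eigenform of some weight $w\ge2$ on some $\Gamma_1(2^sN_0)$, where we may take $s\ge1$ and $N_0\ge5$ odd.

We lower the weight and level as in \cite{AS}. By the Eichler--Shimura isomorphism and Shapiro's lemma, the eigenvalues away from $2N_0$ occur in $H^1(\Gamma_1(2N_0),U)$. Here $U$ is induced from $\operatorname{Sym}^{w-2}\F^2$, and is a finite representation of the Iwahori subgroup of $\GL_2(\Z_2)$. The Hecke operators away from $2N_0$ act functorially in such representations. The Iwahori subgroup is a pro-$2$ group, so the composition factors of $U$ are trivial. Hence the eigenvalues occur in $H^1(\Gamma_1(2N_0),\F)$.

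Since $\Gamma_1(2N_0)$ is free, this space is the reduction of $H^1(\Gamma_1(2N_0),\cO)$. By \cite[Lemme 6.11]{DS} the eigenvalues lift to an eigenform of weight $2$ and level $2N_0$. It is cuspidal because $\rho$ is irreducible. Let $f$ be the associated newform.
\end{proof}

For parts (i) and (ii) of Corollary \ref{cor}, Serre's conjecture is not needed. There $\rho$ is induced from a character of odd order of a real quadratic field. Multiplying this by a quadratic character ramified at exactly one real place gives one of Hecke's forms of weight one. Multiplication by $E_4$ then raises the weight.

Lemma \ref{tau} and Chebotarev's theorem have the following consequence.
\begin{equation}\label{primes}
\text{For every $M$ there are infinitely many primes $q\equiv1\bmod M$ with $a_q\in\cO^\times$.}
\end{equation}

\section{Expressing $\mu_2$ in terms of $h$}\label{red}

From here on $P_L$ is taken over a sufficiently large $\F$, and $L_j:=L\Q_j$.

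\begin{prop}\label{mu}
For a totally real field $L$ we have $\mu_2(L)=0$ if and only if $h(P_L)=[L:\Q]$.
\end{prop}
\begin{proof}
Let $r_j$ be the $2$-rank of the class group of $L_j$. Then $\mu_2(L)=0$ exactly when $r_j$ is bounded \cite[Prop.~13.23]{Wa}. Let $\Sigma$ contain the primes ramified in $L$. The number of finite places of $L_j$ above $\Sigma$ is bounded. So Kummer theory and the unit theorem give
\[
\dim H^1(G_{L_j,\Sigma},\F_2)=[L_j:\Q]+r_j+O(1).
\]

Write $L\cap\Q_\infty=\Q_i$. For $j\ge i$ the module $P_L\otimes\F[[X]](\kappa)/(X^{2^j})$ is a sum of $2^i$ copies of $P_{L_j}$. Its first cohomology has dimension $2^jh(P_L)+O(1)$, by the long exact sequence for multiplication by $X^{2^j}$. Shapiro's lemma now yields
\[
r_j=2^{j-i}\bigl(h(P_L)-[L:\Q]\bigr)+O(1).\qedhere
\]
\end{proof}

\begin{prop}\label{dev}
Theorem \ref{main} holds if $h(\rho)=2$ for every real, absolutely irreducible $\rho$ of dimension $2$.
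\end{prop}
\begin{proof}
A character $\theta:G_\Q\to\F^\times$ cuts out a real abelian field $L'$ of odd degree. The module $P_{L'}$ is a direct sum of characters, one of which is $\theta$. By \cite{FW} and Proposition \ref{mu} we have $h(P_{L'})=[L':\Q]$. Then \eqref{low} forces $h(\theta)=1$.

Now $h$ is subadditive in short exact sequences, and all composition factors of $P_L$ are real. So $h(P_L)\le[L:\Q]$ for $L$ as in Theorem \ref{main}. Apply \eqref{low} and Proposition \ref{mu}.
\end{proof}

In Sections \ref{div}--\ref{pf} we fix such a $\rho$, and a newform $f$ as in Lemma \ref{mod}. Let $\Sigma$ consist of $\infty$ and the primes dividing $2N$. Let $T$ be a stable lattice in the representation of $f$, so that $T/\varpi T\cong\rho$, and let $W=\rho\otimes k(\kappa)$.

\section{Divisibility of modular symbols and zeta elements}\label{div}

\subsection{Modular symbols}

For $r\in\Q$ define
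\[
[r]:=\frac{-\pi i}{\Omega_f}\left(\int_r^{i\infty}+\int_{-r}^{i\infty}\right)f(z)\,dz
=\frac1{\Omega_f}\sum_n \frac{a_n\cos(2\pi nr)}{n^s}\bigg|_{s=1},
\]
and set $[\infty]:=0$. By \cite{Ma,Sh} we may choose $\Omega_f$ so that all $[r]$ lie in $\cO$ and not all lie in $\varpi\cO$. The symbol is even and has period $1$. For each prime $q$,
\begin{equation}\label{hecke}
a_q[r]=\sum_{j\bmod q}\Bigl[\frac{r+j}{q}\Bigr]+\varepsilon(q)[qr],
\end{equation}
where $\varepsilon(q)=0$ if $q\mid N$. For $\gamma=\sm abcd\in\Gamma_0(N)$,
\begin{equation}\label{trans}
[\gamma r]-[\gamma r']=\varepsilon(d)\bigl([r]-[r']\bigr).
\end{equation}

Let $N_0$ be the odd part of $N$. If $N=2N_0$, then $\varepsilon$ is a character modulo $N_0$ and $a_2$ is a root of unity. In this case $f$ is an eigenvector of each Atkin--Lehner matrix
\begin{equation}\label{al}
\gamma=\sm{2a}{b}{2c}{2d},\qquad N_0\mid c,\quad \det\gamma=2,
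\end{equation}
by \cite{AL}. The eigenvalue is a root of unity. It depends only on $d\bmod N_0$, since two such matrices with the same $d\bmod N_0$ differ by an element of $\Gamma_1(N)$. So \eqref{trans} also holds for \eqref{al}, with this eigenvalue in place of $\varepsilon(d)$.

We will use the following theorem of Vaserstein \cite{Va}; see also \cite{Li}. For $M\ge1$, the matrices $\sm1x01$ and $\sm10{Mx}1$ with $x\in\Z[1/2]$ generate a subgroup $E(M)$ of finite index in $\SL_2(\Z[1/2])$. By the congruence subgroup property \cite{Se}, $E(M)$ contains a principal congruence subgroup $\Gamma(M')$ of $\SL_2(\Z)$.

\begin{prop}\label{gen}
The function $D(x):=[x]-[x+1/2]\bmod\varpi$ on $\Z[1/2]/\Z$ is not invariant under multiplication by any of the groups $1+2^s\Z_2$.
\end{prop}
\begin{proof}
Suppose it is invariant under $1+2^s\Z_2$, with $s\ge1$. By \eqref{primes} choose a prime $t\equiv1\bmod 2^sN$ with $a_t$ a unit. Put
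\[
\Phi(r):=[tr]-[r]\bmod\varpi\qquad(r\in\Q\cup\{\infty\}).
\]
This function has period $1$ and satisfies \eqref{hecke} for $q\ne t$. It satisfies \eqref{trans} for $\Gamma_0(Nt)$ and, when $N$ is even, for the matrices \eqref{al} with $N_0t\mid c$. We show that $\Phi=0$.

Our assumption says that $\Phi(x)=\Phi(x+1/2)$ for $x\in\Z[1/2]$. In characteristic $2$, relation \eqref{hecke} at $q=2$ therefore becomes
\[
a_2\Phi(x)=\varepsilon(2)\Phi(2x)\qquad(x\in\Z[1/2]).
\]
If $a_2$ is a unit, then $\Phi$ vanishes on $\Z[1/2]$ by induction on the denominator, starting from $\Phi(0)=0$. Otherwise $N$ is odd, $\varepsilon(2)$ is a unit, and the vanishing is immediate.

Let $M=N_0t$ and $g\in E(M)$. Write $g\infty=a/c$ in lowest terms, so that $M\mid c$. If $N$ is odd or $c$ is even, there is $\gamma\in\Gamma_0(Nt)$ with $\gamma\infty=a/c$. In the remaining case $\gcd(2a,c)=1$, and there is such a $\gamma$ of the form \eqref{al}. In both cases $\gamma^{-1}g$ is an upper triangular element of $\GL_2(\Z[1/2])$, so it sends $0$ into $\Z[1/2]$. The transformation law for $\gamma$ gives
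\[
\Phi(g0)=\Phi(g\infty)\qquad(g\in E(M)).
\]
The left side is unchanged when $g$ is multiplied on the right by a lower triangular generator of $E(M)$. The right side is unchanged by an upper triangular generator. Hence both sides are constant, and equal to $\Phi(\infty)=0$.

Take $\Gamma(M')\subseteq E(M)$ with $Nt\mid M'$. By \eqref{trans}, $\Phi$ is now a $\Gamma(M')$-invariant function on the cusps. Choose a prime $q\equiv1\bmod M'$ with $a_q$ a unit, and let $j$ in \eqref{hecke} run over multiples of $M'$. The cusps $(r+j)/q$ and $qr$ then have the same reduced numerator and denominator modulo $M'$ as $r$. So they are $\Gamma(M')$-equivalent to $r$. Therefore $a_q\Phi=(q+1)\Phi=0$, and $\Phi=0$.

We have shown that $[tr]\equiv[r]\bmod\varpi$ for all $r$. Then \eqref{hecke} at $t$ gives $a_t[r]\equiv(t+1)[r]\equiv0$ for all $r$. This contradicts the choice of $\Omega_f$.
\end{proof}

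\subsection{Zeta elements}

Fix an integer $c>1$ with $c\equiv1\bmod 6N$. Let $\sigma_b$ be the automorphism raising roots of unity to the power $b$. For a prime $\ell$ put
\[
P_\ell:=1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\varepsilon(\ell)\ell^{-1}\sigma_\ell^{-2}.
\]
The space $\mathrm{Fil}^0D_{\mathrm{dR}}(T\otimes\Q_2)$ is a line. After choosing a basis, we regard the dual exponential map $\exp^*$ as taking scalar values.

\begin{theorem}[Kato]\label{kato}
Let $m=2^\nu$ or $m=2^\nu\ell$, where $\nu\ge2$ and $\ell\nmid2Nc$ is prime. For a suitable choice of $T$ there are classes $z_m\in H^1(\Q(\mu_m),T)$, unramified outside $2Nm$, with these properties.
\begin{enumerate}
\item Corestriction sends $z_{2m}$ to $z_m$, and sends $z_{2^\nu\ell}$ to $P_\ell z_{2^\nu}$.
\item There is a constant $\Omega\ne0$ such that, for all $m$ and all even characters $\chi$ modulo $m$,
\[
\sum_{b\bmod m}\chi(b)\exp^*(\sigma_bz_m)=\bigl(c^2-c\overline\chi(c)\bigr)^2\,\frac{L_{Nm}(f,\chi,1)}{\Omega}.
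\]
Here $\exp^*$ is taken at the fixed place above $2$, and the subscript $Nm$ removes the Euler factors at the primes dividing $Nm$.
\end{enumerate}
\end{theorem}

These are the elements \cite[(8.1.3)]{Ka} for the complex conjugate of $f$, with $r=r'=1$ and $d=c$. One takes $S$ to be the set of primes dividing $Nm$, and $\xi\in\SL_2(\Z)$ such that Kato's class $\delta(\overline f,1,\xi)$ has nonzero plus part, as in \cite[13.9]{Ka}. Part (i) is \cite[Prop.~8.12]{Ka}, and (ii) follows from \cite[Thms.~6.6, 9.7]{Ka}. These results include $p=2$ and need no assumption on the image of $\rho$.

Call a field $K$ \emph{admissible} if $K=\Q$, or if $K$ is a real field of $2$-power degree and prime conductor $\ell\nmid2Nc$ in which $2$ splits completely. Write $G=\Gal(K/\Q)$. For a finitely generated $\Lambda[G]$-module $M$, let $G_\Q$ act on $M$ by the inverse of the natural character to $\Lambda[G]^\times$, and set
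\[
\bH(M):=H^1(G_{\Sigma\cup\{\ell\}},T\otimes_\cO M)\otimes_\Lambda A,\qquad M_A:=M\otimes_\Lambda A.
\]
When $K=\Q$ we omit $\ell$. Corestrict the $z_m$ to the fields $K\Q_j$ and apply Shapiro's lemma. This gives $z_K\in\bH(\Lambda[G])$.

The ring $A[G]$ is local with residue field $k$. Both $P_\ell\in\Lambda$ and
\[
u_K:=(c^2-c\sigma_c)^2\prod_{q\mid N_0}(1-a_qq^{-1}\sigma_q^{-1})\in\Lambda[G]
\]
have nonzero image in $k$, so they are units there. Put $Z_K:=u_K^{-1}z_K$. Then
\begin{equation}\label{norm}
\text{the augmentation $\Lambda[G]\to\Lambda$ sends $Z_K$ to $P_\ell Z_\Q$.}
\end{equation}

Next let $\cH:=H^1(\Q_2,T\otimes\Lambda)\otimes A$. Since $2$ splits in $K$, its decomposition group acts on $M$ through $\kappa$. Some element $g$ of that group has $\det(g-1\mid T\otimes\Lambda)\in A^\times$, so $H^0(\Q_2,T\otimes M)\otimes A=0$. The functor $H^2(\Q_2,T\otimes M)\otimes A$ is right exact, and it vanishes by Nakayama's lemma because $H^2(\Q_2,W)=0$. So $H^1(\Q_2,T\otimes M)\otimes A$ is exact in $M$. It follows that $\cH$ is free of rank $2$ over $A$, and that
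\[
H^1(\Q_2,T\otimes M)\otimes A=\cH\otimes_AM_A.
\]
Thus a linear form $\vartheta:\cH\to A$ induces maps $\vartheta:\bH(M)\to M_A$ that are natural in $M$. The global $H^0$ also vanishes after tensoring with $A$, so $\bH$ is left exact.

\begin{prop}\label{prim}
There are a surjective linear form $\vartheta:\cH\to A$ and an integer $a\ge0$ such that $\vartheta(Z_\Q)=\varpi^a$ and $\vartheta(Z_K)\in\varpi^aA[G]$ for every admissible $K$.
\end{prop}
\begin{proof}
Write the localization of $Z_K$ as $\sum_{\sigma\in G}h_{K,\sigma}\sigma^{-1}$ with $h_{K,\sigma}\in\cH$. Let $h_0$ be the localization of $Z_\Q$, and let $\cH'\subseteq\cH$ be the $A$-span of all the $h_{K,\sigma}$, including $h_0$.

It is enough to prove that $h_0\notin\varpi\cH'$. For then $h_0$ belongs to a basis of the free module $\cH'$. So there is a linear form $\vartheta':\cH\to A[1/\varpi]$ with $\vartheta'(h_0)=1$ and $\vartheta'(\cH')=A$. Its image is $\varpi^{-a}A$ for some $a\ge0$, and $\vartheta=\varpi^a\vartheta'$ has the required properties.

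Let $\chi$ run over the even characters of conductor $2^\nu$ with $\nu\ge3$. Let $\mathcal B$ be the ring of $\overline\Q_2$-valued functions of $\chi$, modulo those of finite support. Map $\Lambda$ to $\mathcal B$ by $\gamma\mapsto\chi(\gamma)^{-1}$. Nonzero elements of $\Lambda$ become units by Weierstrass preparation, so $\mathcal B$ is an $A$-algebra.

An element $h$ of $H^1(\Q_2,T\otimes\Lambda)$ is a norm compatible system $(h_j)$ over the completions of the $\Q_j$. With $\mathfrak g$ denoting the Gauss sum, define
\[
e(h)(\chi):=\frac{\Omega\,\mathfrak g(\overline\chi)}{\Omega_f}\sum_{\gamma\in\Gal(\Q_{\nu-2}/\Q)}\chi(\gamma)\exp^*(\gamma h_{\nu-2}).
\]
This extends to an $A$-linear map $e:\cH\to\mathcal B$.

Apply Theorem \ref{kato}(ii) to the products of $\chi$ with the characters of $G$. The element $u_K$ accounts for the factor involving $c$ and for the Euler factors at $N_0$. By orthogonality of characters,
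\[
e(h_{K,\sigma})(\chi)=\frac{\mathfrak g(\overline\chi)}{\Omega_f}\sum_{\ell\nmid n,\ \sigma_n|_K=\sigma}\frac{a_n\chi(n)}{n^s}\bigg|_{s=1}.
\]
The indicator function of this set of $n$ is $\sum_{b\bmod\ell}\eta_be^{2\pi ibn/\ell}$, where $\ell\eta_b$ is an algebraic integer of $K$. As $K$ is real we have $\eta_{-b}=\eta_b$. As $2$ splits in $K$ we have $\eta_b\in\Z_2$. Expanding $\mathfrak g(\overline\chi)\chi(n)$ in additive characters as well, we find
\begin{equation}\label{mt}
e(h_{K,\sigma})(\chi)=\sum_{n\bmod2^\nu}\overline\chi(n)F_{K,\sigma}(n/2^\nu),\qquad
F_{K,\sigma}(x):=\sum_{b\bmod\ell}\eta_b\Bigl[x+\frac b\ell\Bigr].
\end{equation}
The same formula holds for $h_0$ with $F_0(x)=[x]$. These are even $\cO$-valued functions on $\Z[1/2]/\Z$. The ring $\Lambda$ acts on all such functions by $(\sigma_tF)(x)=F(t^{-1}x)$, and the character sum in \eqref{mt} is $\Lambda$-linear in $F$.

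Suppose that $h_0\in\varpi\cH'$. Clearing denominators gives $gh_0=\varpi\sum g_ih_i$, where $g\in\Lambda\smallsetminus\varpi\Lambda$, $g_i\in\Lambda$, and the $h_i$ are among our generators. Let $F=gF_0-\varpi\sum g_iF_i$. For large $\nu$, the function $n\mapsto F(n/2^\nu)$ on odd $n$ is orthogonal to all primitive characters modulo $2^\nu$. For even characters this follows from \eqref{mt}, and for odd ones from parity. So $F(x)=F(x+1/2)$ whenever $x$ has large denominator. Reducing modulo $\varpi$ shows that $gD$ vanishes at these $x$.

For large $s$, the reduction of $g$ in $\F[[X]]$ divides $X^{2^s}=(1+X)^{2^s}-1$. Hence an open subgroup of $\Z_2^\times$ fixes $D$ at all points of large denominator. A smaller open subgroup also fixes the finitely many remaining points. This contradicts Proposition \ref{gen}.
\end{proof}

\section{The auxiliary prime}\label{aux}

Fix $\vartheta$ and $a$ as in Proposition \ref{prim}. Although $\sigma_\infty$ is trivial on $\rho$, it has determinant $-1$ on $T$. So $T^-:=\ker(\sigma_\infty+1)$ is a direct summand of rank one, and $(\sigma_\infty-1)T\subseteq T^-$. Let $W^-$ be the line it spans in $W$. Identify $T/T^-$ with $\cO$ and define
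\[
\operatorname{sg}:\bH(M)\to M_A,\qquad x\mapsto x(\sigma_\infty)\bmod T^-\otimes M.
\]
This is well defined on classes and natural in $M$. A cocycle satisfies $(1+\sigma_\infty)x(\sigma_\infty)=0$. Therefore
\begin{equation}\label{sg}
\operatorname{sg}=0\quad\text{on $\bH(\Lambda)$ and on $\bH(\Lambda[G])$.}
\end{equation}

Define two Selmer groups by
\[
\cS:=\{x\in H^1(G_\Sigma,W):\operatorname{sg}(x)=0\},\qquad \cS_0:=\{x\in\cS:\vartheta(x)=0\}.
\]
Both have $\mathcal F_\infty=W^-$. Let $\cD\subseteq\cD_0\subseteq H^1(G_\Sigma,W^*)$ be their respective dual groups. Elements of $\cD$ are locally trivial at $2$. By \eqref{gw},
\begin{equation}\label{dims}
\dim\cS=1+\dim\cD,\qquad\dim\cS_0=\dim\cD_0.
\end{equation}

Let $x$ and $w$ be cocycles whose classes lie in $\cS_0\times\cD_0$ or in $\cS\times\cD$. The class of $x\cup w$ in $H^2(G_\Sigma,k)$ is then locally trivial everywhere. It is zero, because $H^2(G_\Sigma,\mu_2)$ is the $2$-torsion in the Brauer group of the $\Sigma$-integers of $\Q$. Choose a continuous cochain $\beta:G_\Sigma\to k$ with $d\beta=x\cup w$, that is,
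\begin{equation}\label{beta}
\beta(gg')=\beta(g)+\beta(g')+\langle x(g),gw(g')\rangle.
\end{equation}
For $\varphi\in G_\Sigma$ with $\varphi-1$ invertible on $W$, set
\[
R_\varphi(x,w):=\beta(\varphi)+\bigl\langle(\varphi-1)^{-1}x(\varphi),w(\varphi)\bigr\rangle.
\]
For linear combinations of cocycles we use the corresponding combinations of the $\beta$, so that $R_\varphi$ is bilinear.

Now let $K\ne\Q$ be admissible of conductor $\ell\equiv1\bmod8N$. Write a generator of $G$ as $1+y$, and put $\Lambda_{b,n}:=\Lambda[y]/(\varpi^b,y^n)$. The ring $\Lambda_{1,2}$ is a quotient of $\Lambda[G]$. By \eqref{loc} we have $\bH(\Lambda_{1,1})=H^1(G_\Sigma,W)$.

\begin{lemma}\label{obs}
Let $x$, $w$ be as above, and let $\varphi\in G_\Sigma$ be a Frobenius element at $\ell$ with $\varphi-1$ invertible on $W$. Suppose that $x$ lifts to $\tilde x\in\bH(\Lambda_{1,2})$ with $\operatorname{sg}(\tilde x)=0$. Suppose also that $\vartheta(\tilde x)=0$ or that $w\in\cD$. Then $R_\varphi(x,w)=0$.
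\end{lemma}
\begin{proof}
Let $\psi:G_\Q\to\F_2$ be the character of $\Q(\sqrt\ell)\subseteq K$. The Galois action on $\Lambda_{1,2}$ is by $\kappa(1+y\psi)$. So $\tilde x$ is represented by a cocycle $x+yx'$ with $dx'=\psi\cup x$. Then
\[
\theta:=x'\cup w+\psi\cup\beta
\]
is a $2$-cocycle of $G_{\Sigma\cup\{\ell\}}$ with values in $k$. The sum of its local invariants is $0$.

Every $v\in\Sigma$ splits in $\Q(\sqrt\ell)$. So $x'$ is a cocycle locally at $v$, and the invariant of $\theta$ is the local pairing of $x'$ with $w$. This is $0$ at odd $v$ by \eqref{loc}. It is $0$ at $\infty$ since $x'(\sigma_\infty)\in W^-$. It is $0$ at $2$ since either $x'$ lies in the kernel of $\vartheta$ or $w$ is locally trivial.

On the decomposition group at $\ell$ we have $x=d\alpha$ with $\alpha=(\varphi-1)^{-1}x(\varphi)$. There
\[
\theta=(x'+\psi\cup\alpha)\cup w+\psi\cup(\alpha\cup w+\beta),
\]
and both expressions in parentheses are cocycles. The first product is trivial in cohomology because $H^1(\Q_\ell,W^*)=0$. In the second, $\alpha\cup w+\beta$ is an unramified homomorphism and $\psi$ is ramified. So the invariant at $\ell$ is the value of this homomorphism at $\varphi$, which is $R_\varphi(x,w)$.
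\end{proof}

The next result shows that these obstructions satisfy no algebraic relation as $\ell$ varies.

\begin{prop}\label{cheb}
Let $(x_i)_{i\in I}$ and $(w_j)_{j\in J}$ be cocycles representing linearly independent classes in $H^1(G_\Sigma,W)$ and $H^1(G_\Sigma,W^*)$, respectively. Let $\mathcal P\subseteq I\times J$, and suppose we are given $\beta_{ij}$ with $d\beta_{ij}=x_i\cup w_j$ for $(i,j)\in\mathcal P$. Let $Q$ be a nonzero polynomial on $k^{\mathcal P}$ and let $e\ge2$.

Then there is an admissible field of degree $2^e$ and conductor $\ell\equiv1\bmod8N$, and a Frobenius element $\varphi$ at $\ell$, such that $\varphi-1$ is invertible on $W$ and
\[
Q\bigl((R_\varphi(x_i,w_j))_{(i,j)\in\mathcal P}\bigr)\ne0.
\]
\end{prop}
\begin{proof}
Let $\Delta\subset G_\Sigma$ be the subgroup that is trivial on $\rho$ and on $\mu_{2^\infty}$. Choose $\gamma\in\ker\rho$ with $\kappa(\gamma)\neq1$. It is central in $G_\Sigma/\Delta$, and it acts on $W$ and $W^*$ by the distinct scalars $\kappa(\gamma)^{\pm1}\neq1$. Hence $W\not\cong W^*$, and $H^1(G_\Sigma/\Delta,\cdot)$ vanishes on both. So restriction to $\Delta$ is injective on first cohomology.

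Let $B\subset W^I\oplus(W^*)^J$ be the image of $\Delta$ under the homomorphism $g\mapsto((x_i(g)),(w_j(g)))$. It is stable under $G_\Sigma$. We claim that $B$ spans the whole space over $k$. The modules $W$ and $W^*$ are absolutely irreducible and distinct. So a proper span would be killed by a nonzero linear combination of the projections to $W$, or of those to $W^*$. This would contradict the independence of the classes.

Also $B$ is stable under $\gamma+\gamma^{-1}$. This acts as the scalar $Y=\kappa(\gamma)+\kappa(\gamma)^{-1}$, which is transcendental over $\F_2$. So $B$ is an $\F_2[Y]$-module.

Let $\Delta'$ be the commutator subgroup of $\Delta$. All $x_i$ and $w_j$ vanish on it. By \eqref{beta}, the map $\beta=(\beta_{ij}):\Delta'\to k^{\mathcal P}$ is a homomorphism, and
\[
\beta_{ij}([g,g'])=\langle x_i(g),w_j(g')\rangle+\langle x_i(g'),w_j(g)\rangle\qquad(g,g'\in\Delta).
\]
The right side is the restriction to $B\times B$ of a $k$-bilinear map whose values span $k^{\mathcal P}$. Thus $\beta(\Delta')$ is an $\F_2[Y]$-module that spans $k^{\mathcal P}$. It is therefore Zariski dense.

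Take $\tau$ from Lemma \ref{tau}. Since $\kappa(\tau)=1$, the operator $\tau-1$ is invertible on $W$. For $g\in\Delta'$, equation \eqref{beta} gives
\[
R_{\tau g}(x_i,w_j)=R_\tau(x_i,w_j)+\beta_{ij}(g).
\]
So we may choose $g$ with $Q\ne0$ at $\tau g$.

Both $\tau$ and $g$ fix the field $\Q(\mu_{2^{e+1}N},2^{1/2^e})$. For $g$ this holds because the field is abelian over $\Q(\mu_{2^{e+1}})$. Fixing this field, invertibility of $\varphi-1$, and $Q\ne0$ are all open conditions on $\varphi\in G_\Sigma$. By Chebotarev's theorem they hold for a Frobenius element at some prime $\ell\nmid2Nc$. Then $\ell\equiv1\bmod2^{e+1}N$, and both $-1$ and $2$ are $2^e$th powers modulo $\ell$. So the subfield of $\Q(\mu_\ell)$ of degree $2^e$ is admissible.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

\begin{theorem}\label{two}
If $\rho$ is real, absolutely irreducible and of dimension $2$, then $h(\rho)=2$.
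\end{theorem}
\begin{proof}
We prove that $\cD=0$. Then $\dim\cS=1$ by \eqref{dims}. Since $\cS$ is the kernel of a linear form on $H^1(G_\Sigma,W)$, this gives $h(\rho)\le2$, and \eqref{low} gives equality. Suppose then that $\cD\ne0$.

\medskip
{\bf Choice of $\ell$.} The element $Z_\Q$ is nonzero by Proposition \ref{prim}. Write $Z_\Q=\varpi^{a'}Z'$ in the finitely generated $A$-module $H^1(G_\Sigma,T\otimes\Lambda)\otimes A$, with $a'$ maximal. Applying $\vartheta$ shows that $a'\le a$. The reduction $\overline z\in H^1(G_\Sigma,W)$ of $Z'$ is nonzero, and it lies in $\cS$ by \eqref{sg}.

Choose a basis $w_1,\dots,w_r$ of $\cD_0$ with $w_1\in\cD$. By \eqref{dims} there is a basis $x_1,\dots,x_r$ of $\cS_0$ of the same size. If $\overline z\in\cS_0$ we arrange that $x_1=\overline z$. Otherwise we add the independent class $x_0=\overline z$.

Let $e\geq 2$ be so large that $(1+y)^{2^e}-1\in(\varpi^{a+1},y^{a+2})$. Proposition \ref{cheb} gives an admissible field $K$ of degree $2^e$, and a Frobenius element $\varphi$ at its conductor $\ell$, such that
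\begin{equation}\label{choice}
\det\bigl(R_\varphi(x_i,w_j)\bigr)_{1\le i,j\le r}\ne0\qquad\text{and}\qquad R_\varphi(\overline z,w_1)\ne0.
\end{equation}
The rings $\Lambda_{b,n}$ with $b\le a+1$ and $n\le a+2$ are quotients of $\Lambda[G]$.

\medskip
{\bf Classes modulo $\varpi$.} Let $2\le n\le a+2$. We claim that
\begin{equation}\label{rigid}
x\in\bH(\Lambda_{1,n}),\quad\operatorname{sg}(x)=\vartheta(x)=0\quad\Longrightarrow\quad x\text{ maps to $0$ in }\bH(\Lambda_{1,n-1}).
\end{equation}
Suppose that $x$ vanishes modulo $y^j$, where $0\le j\le n-2$. The sequence
\[
0\longrightarrow\Lambda_{1,n-j}\xrightarrow{\ y^j\ }\Lambda_{1,n}\longrightarrow\Lambda_{1,j}\longrightarrow0
\]
shows that $x$ is the image of some $x^\circ\in\bH(\Lambda_{1,n-j})$. The maps $\operatorname{sg}$ and $\vartheta$ are natural and the first arrow is injective. So $\operatorname{sg}(x^\circ)=\vartheta(x^\circ)=0$.

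The reduction of $x^\circ$ modulo $y$ therefore lies in $\cS_0$, and its reduction modulo $y^2$ is a lift as in Lemma \ref{obs}. Hence the former pairs to $0$ with every $w_i$. By the first condition in \eqref{choice} it is $0$. So $x$ vanishes modulo $y^{j+1}$, and \eqref{rigid} follows by induction.

\medskip
{\bf Dividing $Z_K$ by $\varpi^a$.} We show by induction that $Z_K$ maps to $0$ in $\bH(\Lambda_{b,a+2-b})$ for $0\le b\le a$. For $b=0$ there is nothing to prove.

Assume the statement for some $b\le a$ and put $n=a+2-b$. The sequence
\[
0\longrightarrow\Lambda_{1,n}\xrightarrow{\ \varpi^b\ }\Lambda_{b+1,n}\longrightarrow\Lambda_{b,n}\longrightarrow0
\]
shows that the image of $Z_K$ in $\bH(\Lambda_{b+1,n})$ comes from a unique $x^{(b)}\in\bH(\Lambda_{1,n})$. By \eqref{sg} and naturality, $\operatorname{sg}(x^{(b)})=0$.

If $b<a$, then also $\vartheta(x^{(b)})=0$, because $\vartheta(Z_K)\in\varpi^aA[G]$. So $x^{(b)}$ vanishes modulo $y^{n-1}$ by \eqref{rigid}. Thus $Z_K$ maps to $0$ in $\bH(\Lambda_{b+1,n-1})$, which completes the induction. Taking $b=a$ gives a class $x^{(a)}\in\bH(\Lambda_{1,2})$ with $\operatorname{sg}(x^{(a)})=0$.

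\medskip
{\bf The contradiction.} Set $y=0$. By \eqref{norm}, $Z_K$ becomes $P_\ell\varpi^{a'}Z'$. Its image in $\bH(\Lambda_{a'+1,1})$ is the image of $P_\ell\overline z\ne0$ under the injection induced by $\varpi^{a'}$. On the other hand its image in $\bH(\Lambda_{a,1})$ is $0$. So $a'=a$, and $x^{(a)}$ reduces to $P_\ell\overline z$ modulo $y$.

Therefore $P_\ell^{-1}x^{(a)}$ is a lift of $\overline z$ killed by $\operatorname{sg}$. Since $w_1\in\cD$, Lemma \ref{obs} gives $R_\varphi(\overline z,w_1)=0$. This contradicts \eqref{choice}.
\end{proof}

Theorem \ref{main} now follows from Theorem \ref{two} and Proposition \ref{dev}.

\begin{proof}[Proof of Corollary \ref{cor}]
If $L$ is abelian over a quadratic field $F$, then $P_L$ has a filtration whose quotients are induced from characters of $G_F$. These have dimension $2$, which gives (i). For (ii), the irreducible representations of $S_4$ in characteristic $2$ have dimensions $1$ and $2$. For (iii), the permutation module of $A_5\cong\SL_2(\F_4)$ on six points has composition factors of dimensions $1,1,2,2$.

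If $L'/L$ is a Galois $2$-extension, then $P_{L'}$ is filtered by copies of $P_L$. If $L'/\Q$ is abelian, then $P_{LL'}$ is a summand of $P_L\otimes P_{L'}$. Its composition factors are then twists of those of $P_L$ by characters. This proves (iv).
\end{proof}

\section{Further results for zeta values}\label{further}

Let $L$ be as in Theorem \ref{main}, and put $d_j=[L_j:\Q]$. Tate's formula \cite{Ta} gives the $2$-rank of $K_2(\cO_{L_j})$ as $d_j+s_j-1$ plus the $2$-rank of the class group of $\cO_{L_j}[1/2]$. Here $s_j$ is the number of primes above $2$. So Theorem \ref{main} shows that
\[
\operatorname{rank}_2K_2(\cO_{L_j})=d_j+O(1).
\]
These are the groups whose orders appear as the numerators of $\zeta_{L_j}(-1)$ in the Birch--Tate formula.

We can also say where any further power of $2$ in the zeta values must come from. Let $\nu_2$ be the $2$-adic valuation and let $\mathcal L_j(s)=\zeta_{L_j(i)}(s)/\zeta_{L_j}(s)$. Define $\delta_j$ so that the units of $L_j$ realize exactly $2^{d_j-\delta_j}$ sign patterns at the real places.

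\begin{cor}\label{signs}
For $L$ as in Theorem \ref{main}, the following are equivalent:
\[
\text{\rm(i) }\ \nu_2(\mathcal L_j(0))=d_j+O(j);\qquad
\text{\rm(ii) }\ \mu_2(L(i))=0;\qquad
\text{\rm(iii) }\ \delta_j=O(j).
\]
\end{cor}
\begin{proof}
Let $H_j$ and $H'_j$ be the class numbers of $L_j$ and $L_j(i)$. Theorem \ref{main} gives $\nu_2(H_j)=O(j)$. By the analytic class number formula,
\[
\mathcal L_j(0)=\frac{2^{d_j}H'_j}{Q_j\omega_jH_j},
\]
where $Q_j\in\{1,2\}$ and $\omega_j$ is the number of roots of unity in $L_j(i)$. So $\nu_2(\mathcal L_j(0))=d_j+\nu_2(H'_j)+O(j)$, and (i) is equivalent to (ii).

All $d_j$ real places ramify in $L_j(i)/L_j$, along with a bounded number of finite places. By the Hasse norm theorem, the units that are norms have index $2^{d_j-\delta_j+O(1)}$ in the unit group. Let $C_j$ be the group of ideal classes of $L_j(i)$ fixed by conjugation. Chevalley's ambiguous class number formula gives
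\[
\nu_2(\#C_j)=\nu_2(H_j)+\delta_j+O(1)=\delta_j+O(j).
\]
Since $\#C_j$ divides $H_j'$, we see that (ii) implies (iii).

Conversely, the $2$-rank of the class group of $L_j(i)$ is at most $2\nu_2(\#C_j)$. Under (iii) this is $O(j)$. A positive $\mu$-invariant would make the rank grow like $2^j$, so (ii) holds.
\end{proof}

We have not proved that these three conditions hold. Theorem \ref{two} shows that $H^1(G_\Sigma,W)$ and $H^1(\R,W)$ both have dimension $2$, and its proof shows that the localization map between them is nonzero. The conditions would follow if that map were always bijective. This remains open, as does Conjecture \ref{con} for these fields at odd primes.

\end{document}
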